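\documentclass[a4paper,10pt]{amsart}
\usepackage[OT2,T1]{fontenc}
\usepackage{amsmath,amssymb}
\DeclareSymbolFont{cyr}{OT2}{wncyr}{m}{n}
\DeclareMathSymbol{\Sha}{\mathalpha}{cyr}{"58}
\newtheorem{theo}{Theorem}[section]
\newtheorem{prop}[theo]{Proposition}
\newtheorem{lem}[theo]{Lemma}
\newtheorem{cor}[theo]{Corollary}
\theoremstyle{remark}
\newtheorem{rema}[theo]{Remark}
\def\Z{{\bf Z}}\def\Q{{\bf Q}}\def\A{{\bf A}}\def\Gm{{\bf G}_m}
\def\TT{{\bf T}}\def\VV{{\bf V}}\def\EE{{\mathbb E}}\def\LL{{\mathbb L}}
\def\cG{{\mathcal G}}\def\cY{{\mathcal Y}}\def\cO{{\mathcal O}}
\def\cE{{\mathcal E}}\def\cH{{\mathcal H}}\def\cP{{\mathcal P}}
\def\cX{{\mathcal X}}\def\cZ{{\mathcal Z}}\def\cN{{\mathcal N}}
\def\ov{\overline}
\DeclareMathOperator{\Hom}{Hom}\DeclareMathOperator{\Sel}{Sel}
\DeclareMathOperator{\Pic}{Pic}\DeclareMathOperator{\Fil}{Fil}
\DeclareMathOperator{\Lie}{Lie}\DeclareMathOperator{\inv}{inv}
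\DeclareMathOperator{\Div}{Div}

\title[Semi-abelian varieties over $p$-adic function fields]{Local-global questions for semi-abelian varieties and their subvarieties over $p$-adic function fields}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\noindent{\small {\bf Abstract.} Over the function field of a $p$-adic curve, Harari and Szamuely proved a duality theorem for Tate--Shafarevich groups of tori, and deduced that a reciprocity obstruction governs the Hasse principle for torsors under tori. We extend the duality to all semi-abelian varieties. We then show that the reciprocity obstruction is the only one for every closed subvariety of a torsor under a semi-abelian variety that contains no cosets other than those of tori. This includes all proper curves of genus at least 2, with no hypothesis on Tate--Shafarevich groups or on isotriviality. In genus 1 the statement is false.}

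\setcounter{section}{-1}
\section{Introduction}

Let $k$ be a finite extension of $\Q_p$ and $K$ the function field of a smooth proper geometrically integral $k$-curve $X$. Taking the closed points $v$ of $X$ as places, one defines adelic points and Tate--Shafarevich groups as over a number field. Harari and Szamuely proved that for a $K$-torus $T$ with dual torus $T'$ the groups $\Sha^1(T)$ and $\Sha^2(T')$ are finite and dual to each other (\cite{HS}, Theorem 4.1). They also studied the {\em reciprocity pairing}
$$Y(\A_K)\times H^3(Y,\Q/\Z(2))\to\Q/\Z,\qquad ((P_v),\alpha)\mapsto\sum_v\inv_v\alpha(P_v)$$
of a $K$-variety $Y$, which vanishes on rational points. They showed that a torsor under a torus is trivial once it has an adelic point orthogonal to the classes that become constant over every $K_v$ (\cite{HS}, Theorem 5.1).

Later work has mostly concerned linear groups. Izquierdo \cite{Iz1} treated groups of multiplicative type and higher local base fields, Linh \cite{Li} treated certain homogeneous spaces of ${\rm SL}_n$, and Tian \cite{Ti} compared the reciprocity obstruction with descent obstructions. For abelian varieties, Izquierdo \cite{Iz2} obtained duality theorems under local hypotheses. We know of no earlier result on the sufficiency of the reciprocity obstruction for curves of higher genus.

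We begin with duality. For a semi-abelian variety $G$ over $K$ put
$$G':=\varinjlim_n\Hom({}_nG,\Q/\Z(2)).$$
Kummer theory and the cup product give pairings $G(K_v)\times H^2(K_v,G')\to\Q/\Z$. Let $\Sel^2(G')$ be the group of classes in $H^2(K,G')$ orthogonal to $G(K_v)$ for all $v$. A bar will denote the quotient by the maximal divisible subgroup.

\begin{theo}\label{introdual}{\rm (= Theorem \ref{dual})} For every semi-abelian variety $G$ over $K$ and every prime $\ell$, including $p$, there is a perfect pairing of finite groups
$$\ov{\Sha^1(G)}\{\ell\}\times\ov{\Sel^2(G')}\{\ell\}\to\Q/\Z.$$
\end{theo}

For a torus one has $\Sel^2(G')=\Sha^2(T')$ and both groups are finite (\cite{HS}, Propositions 2.2 and 3.4), so this contains the duality theorem of \cite{HS}. In general neither the bars nor the local conditions can be simplified (Proposition \ref{examples}). For torsors we deduce:

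\begin{theo}{\rm (= Theorem \ref{torsors})} Let $Y$ be a $G$-torsor with $Y(\A_K)\neq\emptyset$. Every finite subgroup of $H^3(Y,\Q/\Z(2))$ is orthogonal to some adelic point if and only if $[Y]$ lies in the maximal divisible subgroup of $\Sha^1(G)$.
\end{theo}

Over a number field, the analogous theory (see \cite{HS1}) is completed by the conjecture that $\Sha^1(G)$ is finite. Over $K$ this finiteness is false. Our main result says that, nevertheless, the divisible subgroup does no harm on most subvarieties. By a {\em coset} in $Y$ we mean the orbit of a $\ov K$-point under a semi-abelian subvariety of $G_{\ov K}$, possibly zero.

\begin{theo}\label{intromain}{\rm (= Theorem \ref{main} (2))} Let $Z$ be a closed subvariety of a $G$-torsor $Y$, such that every coset contained in $Z_{\ov K}$ is a coset of a torus. If $(P_v)\in Z(\A_K)$ is orthogonal to $H^3(Y,\Q/\Z(2))$, there is a unique $P\in Z(K)$ with $P_v-P\in\bigcap_n nG(K_v)$ for all $v$.
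\end{theo}

Torsors under tori satisfy the hypothesis, and so do curves of genus at least 2 in their Albanese torsors. This settles the question for proper curves.

\begin{cor}{\rm (= Corollary \ref{curves})} The reciprocity obstruction is the only obstruction to the Hasse principle for smooth proper geometrically integral $K$-curves of genus $g\neq1$. For $g=1$ it is not always the only one.
\end{cor}

In particular the hypothesis on cosets cannot be dropped. Without it we still show that an orthogonal adelic point reduces into a finite union of cosets contained in $Z$. For curves over number fields the corresponding statement is a well-known open question of Scharaschkin and Skorobogatov (see \cite{St}). Over global function fields it was proved by Poonen and Voloch \cite{PV} for coset-free subvarieties of suitable abelian varieties, and by Creutz and Voloch \cite{CV} for nonisotrivial curves of genus at least 2, by methods specific to positive characteristic.

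Here is an outline of the proof of Theorem \ref{intromain}. The reductions of the $P_v$ form a set-theoretic section $z$ over an open subset of $X$. Relative $p$-adic Hodge theory shows that $z$ is locally analytic and solves an algebraic differential equation (Section \ref{sdiff}). As in the work of Betts and Stix \cite{BS} on Galois sections, the link between Galois representations and parallel transport is a theorem of Shimizu. The Zariski closure of each germ of $z$ is then a coset (Section \ref{sgerm}); this step adapts the jet space method of Pillay and Ziegler \cite{PZ}, which continues the work of Manin and Buium on the Mordell--Lang problem. What remains is a torsion-valued discrepancy, which is removed by the Manin--Mumford theorem and by a vanishing theorem for Tate modules (Section \ref{svan}).

\bigskip
\noindent{\bf Notation and conventions.} Cohomology is \'etale, and continuous for profinite coefficients.\smallskip

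\noindent{\em Abelian groups.} We write ${}_nM$, $M\{\ell\}$, $\Div M$ and $M^D$ for the $n$-torsion, the $\ell$-primary torsion, the maximal divisible subgroup and the Pontryagin dual of $M$.\smallskip

\noindent{\em Function fields.} The completion $K_v$ has ring of integers $\cO_v$ and residue field $\kappa(v)$. The letters $U,U'$ denote nonempty affine open subsets of $X$, and $\kappa$ denotes a finite extension of $k$. Recall from \cite{HS} that $K$ has cohomological dimension 3, that there are isomorphisms $\inv_v:H^3(K_v,\Q/\Z(2))\to\Q/\Z$ whose sum vanishes on global classes, and that $H^3(\cO_v,\Q/\Z(2))=0$. We define $H^i_c(U,-)$ by the shifted cone of $R\Gamma(U,-)\to\bigoplus_{v\notin U}R\Gamma(K_v,-)$. If $C$ is a bounded complex of $\Z/n$-modules with finite locally constant cohomology, this is the usual compact support cohomology. With $C'=R\mathcal{H}om_{\Z/n}(C,\mu_n^{\otimes2})$, the pairings of finite groups
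\begin{equation}\label{AV}
H^i_c(U,C)\times H^{4-i}(U,C')\to\Q/\Z
\end{equation}
are perfect (see \cite{HS}, \S1; the case of a complex follows by the five lemma). When $K$ is replaced by a finite extension, $k$ is replaced by the new constant field, and $X$, $U$ by their normalizations.\smallskip

\noindent{\em Semi-abelian varieties.} We write $0\to T\to G\to A\to0$ with $T$ a torus and $A$ an abelian variety. The set $U$ is always so small that $G$ extends to an extension $\cG$ of an abelian $U$-scheme by a $U$-torus. Put $F_n={}_nG$ and $\TT G=\varprojlim F_n$, and let $\TT_\ell G$, $\VV_\ell G$ be the $\ell$-adic Tate modules. The Kummer maps to $H^1(-,F_n)$ and $H^1(-,\TT G)$ are $\delta_n$ and $\delta$.

For $x\in U(\kappa)$ the group $\cG_x(\kappa)$ has the form $\Z^a\times\Z_p^b\times(\text{finite})$. So $\delta$ is injective on it, the kernel of the map to $H^1(\kappa,\VV_p\cG_x)$ is the torsion subgroup, and $H^0(\kappa,\TT\cG_x)=0$. The order of $\cG_x(\kappa)_{\rm tors}$ is locally bounded on $U(\kappa)$. Indeed, in the abelian scheme a fibrewise torsion-free open subgroup has locally bounded index by compactness, and the fibres of the torus split over extensions of bounded degree.

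\section{Coverings and the reciprocity pairing}

Put $G(\A_U)=\prod_{v\notin U}G(K_v)\times\prod_{v\in U}\cG(\cO_v)$.

\begin{lem}\label{class} $(1)$ If $v\in U$ and $\cY$ is a $\cG$-torsor over $\cO_v$, then $\cY(K_v)=T(K_v)+\cY(\cO_v)$. Hence a $G$-torsor has an adelic point if and only if its class is in $\Sha^1(G)$.

\noindent $(2)$ For each $n>0$ and $U$ small enough, $G(\A_K)=G(K)+G(\A_U)+nG(\A_K)$.
\end{lem}

\begin{proof} (1) The image of a $K_v$-point in the quotient of $\cY$ by the torus extends to $\cO_v$ by properness. The fibre above it is a generically trivial torsor under an $\cO_v$-torus. It is trivial, since over the maximal unramified extension the integral points of the torus form a Galois direct summand of the rational points.

(2) Start with any $U$. Choose a map from a quasi-trivial torus to $T$, both split by the same Galois \'etale cover of $U$, which is surjective on the cocharacters fixed by each subgroup of the Galois group. By (1), the group $G(\A_K)/(G(K)+G(\A_U))$ is a quotient of the same group for the quasi-trivial torus, that is, of a finite sum of groups $\Pic U_i$ with $U_i$ finite \'etale over $U$. As $\Pic U_i/n\subset H^2(U_i,\mu_n)$ is finite, finitely many adeles generate this group modulo $n$. Shrink $U$ to make them integral.
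\end{proof}

Let $\cY$ be a $\cG$-torsor over $U$ with generic fibre $Y$. An {\em $n$-covering} is a torsor $\cY_n$ with a map $f:\cY_n\to\cY$ such that $f(g+y)=ng+f(y)$. A point $P$ of $\cY$ defines the covering $g\mapsto ng+P$, and up to isomorphism this is the only covering to which $P$ lifts.

Let $0\to\cG\to\cE\to\Z\to0$ be the extension whose fibre over $1$ is $\cY$, and put $C_n=\cE\otimes^{\bf L}\Z/n$. There are exact triangles
$$F_n[1]\to C_n\to\Z/n,\qquad \mu_n^{\otimes2}\to C_n'\to F_n'[-1].$$
For a $U$-scheme $S$, the group $H^0(S,C_n)$ classifies $\cE$-torsors with a map to $\cE$ that is equivariant for multiplication by $n$. Taking the preimage of $\cY$ identifies its elements of degree $1\in\Z/n$ with the isomorphism classes of $n$-coverings of $\cY_S$. The class $[P]\in H^0(S,C_n)$ of $P\in\cY(S)\subset\cE(S)$ corresponds to the covering defined by $P$. In particular $\cY$ has finitely many $n$-coverings. By excision, a covering over $U'\subset U$ extends to $U$ if for each $v\in U\setminus U'$ some point of $\cY(\cO_v)$ lifts to it over $K_v$.

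For $a\in H^3(K,C_n')$ let $a_Y\in H^3(Y,\Q/\Z(2))$ be the cup product of $a$ with the class $[{\rm id}_Y]\in H^0(Y,C_n)$. Thus $a_Y(P_v)=[P_v]\cup a$. The following is a form of finite abelian descent (compare \cite{Ti}).

\begin{prop}\label{descent} Let $P\in Y(\A_K)$ be integral over $U$.

\noindent $(1)$ If $U'\subset U$ and $P$ is orthogonal to $a_Y$ for all $a\in H^3(U',C_n')$, there is an $n$-covering of $\cY$ to which $P_v$ lifts for all $v\notin U'$.

\noindent $(2)$ If $P$ is orthogonal to $a_Y$ for all $a\in H^3(K,C_n')$, there is an $n$-covering of $\cY$ to which all $P_v$ lift.
\end{prop}

\begin{proof} In (1) the terms with $v\in U'$ vanish by integrality. By (\ref{AV}) the sequence
$$H^0(U',C_n)\to\bigoplus_{v\notin U'}H^0(K_v,C_n)\to H^3(U',C_n')^D$$
is exact, so $([P_v])_{v\notin U'}$ comes from a class over $U'$. This class has degree 1, and the resulting covering extends to $U$. For (2), note that the coverings given by (1) form nonempty finite sets that decrease with $U'$.
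\end{proof}

Given $\beta\in H^2(K,G')$, choose $\beta_n\in H^2(K,F_n')$ above it. As $H^4(K,\mu_n^{\otimes2})=0$, it lifts to some $a\in H^3(K,C'_n)$. For $P\in Y(\A_K)$ set
$$\langle Y,P,\beta\rangle=\sum_v\inv_v a_Y(P_v).$$
By the reciprocity law and the compatibility with the maps $C_{mn}\to C_n$, this does not depend on the choices.

\begin{lem}\label{formula} Suppose that $\cY$ and $\beta_n$ are defined over $U$ and that $P$ is integral over $U$. Let $\xi\in H^1_c(U,\cG)$ be the class of $\cY$ with the trivializations $(P_v)_{v\notin U}$. Then, up to a universal sign, $\langle Y,P,\beta\rangle=\delta_n(\xi)\cup\beta_n$ for the pairing $(\ref{AV})$.
\end{lem}

\begin{proof} As $H^4(U,\mu_n^{\otimes 2})=0$, we may take $a\in H^3(U,C_n')$. The push-out of $\cY$ to $\cE$ is trivialized by the inclusion $\cY\subset\cE$. So the image of $\xi$ in $H^1_c(U,\cE)$ is, up to sign, the boundary of $(P_v)_{v\notin U}$. Hence the image of $\delta_n(\xi)\in H^2_c(U,F_n)$ in $H^1_c(U,C_n)$ is, up to sign, the boundary of $([P_v])_{v\notin U}$. Now take the cup product with $a$.
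\end{proof}

Consequently $\langle Y,P,\beta\rangle$ is additive in $(Y,P)$ for the contracted product, and $\langle G,g,\beta\rangle=\pm\sum_v\inv_v(\delta_n(g_v)\cup\beta_n)$ for $g\in G(\A_K)$.

\section{The global duality theorem}

For $\beta\in\Sel^2(G')$ the value $\langle Y,P,\beta\rangle$ is therefore independent of $P$. We denote it by $\langle Y,\beta\rangle$.

\begin{theo}\label{dual} The left and right kernels of the pairing
$$\langle\ ,\ \rangle:\Sha^1(G)\times\Sel^2(G')\to\Q/\Z$$
are the maximal divisible subgroups. For each prime $\ell$ the $\ell$-primary parts of the two quotients are finite.
\end{theo}

\begin{proof} For given $n$, take $U$ as in Lemma \ref{class} (2). The map
$$\phi_n:G(\A_K)\to H^2(K,F_n')^D,\qquad g\mapsto\langle G,g,-\rangle$$
kills $G(K)$ and $nG(\A_K)$, and is continuous on the profinite group $G(\A_U)/n$. Hence its image is closed.\smallskip

\noindent{\em Finiteness.} An element of ${}_n\Sha^1(G)$ is represented by an $n$-covering $f:Y\to G$ with an adelic point $P$. Translating $P$ by an adele and $f$ by a rational point, we can arrange that $f(P)\in G(\A_U)$. The covering then extends to $U$. So ${}_n\Sha^1(G)$ is finite. It follows that $\ov{\Sha^1(G)}\{\ell\}$ is finite and $\Div\Sha^1(G)=\bigcap_n n\Sha^1(G)$. Both groups in the pairing are torsion, so their divisible subgroups lie in the kernels.\smallskip

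\noindent{\em The left kernel.} Let $Y$ be in the left kernel and $P\in Y(\A_K)$. The character $\langle Y,P,-\rangle$ of $H^2(K,F_n')$ vanishes on the annihilator of the image of $\phi_n$, so it equals $\phi_n(g)$ for some $g$. By Proposition \ref{descent}, the point $P-g$ lifts to an $n$-covering $Y_n$. Then $[Y]=n[Y_n]\in n\Sha^1(G)$.\smallskip

\noindent{\em The right kernel.} Let $\beta$ lie in the right kernel $R$, and represent it by $\beta_m\in H^2(U,F_m')$, shrinking $U$ if necessary. We first show that $\beta\in nH^2(K,G')$. For this it suffices that the boundary $\partial\beta_m\in H^3(U,F_n')$ for
$$0\to F_n'\to F_{mn}'\to F_m'\to0$$
vanishes over $K$. If it does not, then by (\ref{AV}) the sets $\{\xi\in H^1_c(U',F_n):\xi\cup\partial\beta_m\ne0\}$, for $U'\subset U$, form an inverse system of nonempty finite sets. Choose a compatible family $(\xi_{U'})$. Its members have the same image in $H^1(K,F_n)$ (\cite{HS}, Proposition 3.1 (3)), and this image is trivial at every place. Hence the image of $\xi_U$ in $H^1_c(U,\cG)$ is a torsor with trivializations whose generic fibre $Y$ is in $\Sha^1(G)$. It has integral points at all $v\in U$ by Lemma \ref{class} (1). On $H^1_c(U,F_n)$ the map $\delta_m$ is the boundary for $0\to F_m\to F_{mn}\to F_n\to0$. So Lemma \ref{formula} gives $\langle Y,\beta\rangle=\pm\xi_U\cup\partial\beta_m\neq0$, a contradiction.

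Write $\beta=n\beta'$ and consider the character $\chi=\langle G,-,\beta'\rangle$ of $G(\A_K)$. It kills $G(K)$ and $nG(\A_K)$, and is continuous on $G(\A_U)/n$. If $\phi_n(g)=0$, then $g$ lifts to an adelic point $P$ of an $n$-covering $Y\to G$. The pair $(G,g)$ is $n$ times $(Y,P)$, so $\chi(g)=\langle Y,\beta\rangle=0$. By Pontryagin duality $\chi$ is therefore induced by some $\gamma\in H^2(K,F_n')$. Now $\beta'-\gamma\in\Sel^2(G')$ and $n(\beta'-\gamma)=\beta$.

Thus $R\subset n\Sel^2(G')$ for all $n$. The $\ell$-primary part of $\Sel^2(G')/R$ embeds in the finite group $(\ov{\Sha^1(G)}\{\ell\})^D$, so it is killed by some $\ell^c$. Then $R\{\ell\}\subset\ell^{c+1}\Sel^2(G')\{\ell\}\subset\ell R$, and $R$ is divisible.
\end{proof}

The use of orthogonal local conditions here follows Flach's generalization of the Cassels--Tate pairing \cite{Fl}.

\section{The reciprocity obstruction for torsors}

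\begin{theo}\label{torsors} For a $G$-torsor $Y$ with $Y(\A_K)\neq\emptyset$ the following are equivalent.
\begin{enumerate}
\item $[Y]\in\Div\Sha^1(G)$.
\item Every finite subgroup of $H^3(Y,\Q/\Z(2))$ is orthogonal to some adelic point.
\item Every class in $H^3(Y,\Q/\Z(2))$ that takes a single value on each $Y(K_v)$ is orthogonal to $Y(\A_K)$.
\end{enumerate}
\end{theo}

The proof uses an observation made by Creutz \cite{Cr} for Brauer groups. If $[Y]$ lies in a divisible subgroup of $H^1(K,G)$, there is a {\em tower} $\dots\to Y_{3!}\to Y_{2!}\to Y$ of torsors with classes in that subgroup, where $Y_{n!}$ is an $n$-covering of $Y_{(n-1)!}$. Multiplication by $n$ acts as $n^q$ on $H^q(G_{\ov K},\Z/m)$. So the Hochschild--Serre spectral sequence gives, for every field $L\supset K$,
\begin{equation}\label{tower}
\varinjlim H^3(Y_{n!}\times_KL,\Q/\Z(2))=H^3(L,\Q/\Z(2)).
\end{equation}

\begin{proof}[Proof of Theorem \ref{torsors}] Assume (1) and take a tower in $\Div\Sha^1(G)$. A finite subgroup becomes constant on some $Y_{n!}$, and the image of an adelic point of $Y_{n!}$ is orthogonal to it. This gives (2), which clearly implies (3). For $\beta\in\Sel^2(G')$ the class $a_Y$ takes a single value on each $Y(K_v)$, so (3) implies (1) by Theorem \ref{dual}.
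\end{proof}

Neither of the following phenomena occurs for tori.

\begin{prop}\label{examples} For every $p$ and for suitable $K$, there are curves $Y$ of genus $1$ over $K$ with $Y(K)=\emptyset$ and $Y(\A_K)\neq\emptyset$ of each of the following kinds.

\noindent $(1)$ The class $[Y]$ is in $\Div\Sha^1(G)$, where $G$ is the Jacobian, and some adelic point is orthogonal to all of $H^3(Y,\Q/\Z(2))$.

\noindent $(2)$ The class $[Y]$ is not in $\Div\Sha^1(G)$, but $Y(\A_K)$ is orthogonal to all classes that become constant over every $K_v$. In particular $[Y]$ is orthogonal to $\Sha^2(G')$.
\end{prop}

\begin{proof} Let $X$ be an elliptic curve over $k$ with good reduction, $E$ an elliptic curve over $k$ not isogenous to $X$, and $G=E_K$. Fix $\ell\neq p$. Since $E(K)\otimes\Q_\ell/\Z_\ell=E(k)\otimes\Q_\ell/\Z_\ell=0$, the group $H^1(X,E\{\ell\})$ injects into $H^1(K,G)$. The groups $H^1(\kappa,E\{\ell\})$ are finite by the local Euler characteristic formula.

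(1) Take $E$ with the same reduction as $X$. This is possible because the lifts of the reduction have uncountably many $j$-invariants. Then $\TT_\ell X\cong\TT_\ell E$ as Galois modules, so the isogenies $\ell^r:X\to X$ define a class in $H^1(X,\TT_\ell E)$. This class gives a map $\Q_\ell/\Z_\ell\to H^1(X,E\{\ell\})$, which is injective already over $\ov k$. Its image is divisible, so it dies in each $H^1(\kappa(v),E\{\ell\})$ and lies in $\Div\Sha^1(G)$. Let $Y$ be a nonzero element, and take a tower in $\Div\Sha^1(G)$. The images of the $Y_{n!}(K_v)$ in $Y(K_v)$ are nested cosets of the groups $n!E(K_v)$. They have a common point $P_v$, because $E(K_v)/n=E(\kappa(v))/n$ and $E(\kappa(v))$ is compact. By (\ref{tower}), the point $(P_v)$ is orthogonal to every class.

(2) Take for $E$ a Tate curve, and enlarge $k$ so that $H^1(X,\mu_\ell)$ contains a geometrically nontrivial class. Let $Y$ be its image under $\mu_\ell\subset E$. This is nonzero. It is locally trivial by Hilbert's Theorem 90, since $\mu_\ell\to E(\ov k)$ factors through $\ov k{}^\times$. Locally trivial coverings of $G$ extend over all of $X$, so $\Sha^1(G)\{\ell\}\subset H^1(X,E\{\ell\})$. This group is finite because $\Hom_k(\VV_\ell X,\VV_\ell E)=0$ by weights. So $[Y]\notin\Div\Sha^1(G)$.

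On the other hand, $[Y]$ comes from the divisible group $H^1(K,\mu_{\ell^\infty})=K^\times\otimes\Q_\ell/\Z_\ell$, so $Y$ has a tower. By (\ref{tower}), a class $\alpha$ on $Y$ becomes equal in the tower to some $\alpha_0\in H^3(K,\Q/\Z(2))$. If $\alpha$ is constant over each $K_v$, the constants are the localizations of $\alpha_0$, and their invariants add up to $0$.
\end{proof}

\section{A differential equation for adelic points}\label{sdiff}

A {\em pseudo-section} of $\cG$ is a class $s\in H^1(U,\TT G)$ whose value at each closed point $x\in U$ is $\delta(z(x))$ for some $z(x)\in\cG_x(\kappa(x))$; compare the discrete Selmer groups of \cite{ST}. The point $z(x)$ is unique, and we regard $z$ as a map $U(\kappa)\to\cG(\kappa)$ for each $\kappa$. Pseudo-sections form a group containing $\cG(U)$. They can be pushed forward by homomorphisms and pulled back to finite extensions of $K$.

We use the following results.\smallskip

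\noindent{\bf (A)} On a smooth connected $k$-variety $S$, a $\Q_p$-local system that is de Rham at one closed point is de Rham (\cite{LZ}, Theorem 3.9). There is an exact tensor functor $D$ from de Rham local systems to filtered algebraic vector bundles with regular integrable connection. It commutes with pullback, equals $D_{\rm dR}$ at closed points, and satisfies $\dim H^0(S_{\ov k},\LL)=\dim H^0_{\rm dR}(S,D(\LL))$ (\cite{DLLZ}, Theorem 1.1 and \S4.1).\smallskip

\noindent{\bf (B)} Let $\LL$ be de Rham and let $y_0,y$ be $\kappa$-points of a closed polydisc on which $D(\LL)$ has a basis of horizontal sections. Then parallel transport from $y_0$ to $y$ is induced by an isomorphism of $(\varphi,N,{\rm Gal})$-modules $D_{\rm pst}(\LL_{y_0})\cong D_{\rm pst}(\LL_y)$ (\cite{Sh}; in this form \cite{BS}, Theorem 3.22). We have $H^0(\kappa,\LL_y)=D_{\rm cris}(\LL_y)^{\varphi=1}\cap\Fil^0$. Therefore {\em the parallel transport of a Galois invariant vector is Galois invariant whenever it lies in $\Fil^0$.}\smallskip

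\noindent{\bf (C)} The connection $D(\VV_pA)$ is dual to the Gauss--Manin connection (\cite{Sc}, Theorem 8.8 and \cite{DLLZ}, \S4.1). Its differential Galois group thus has semisimple identity component (\cite{De}, Corollaire 4.2.9), while that of $D(\VV_pT)$ is finite. Hence for $\cH:=D(\VV_pG)$, and for any extension of $\cO_U$ by $\cH$, {\em the identity component of the differential Galois group has no nontrivial character.}\smallskip

By the Hodge--Tate decomposition, $\Fil^1\cH=0$, the quotient $\cH/\Fil^0\cH$ has rank $\dim G$, and $\Fil^0\cH$ injects into $D(\VV_pA)$.

Let $s$ be a pseudo-section and $u\in H^1(\cG,\TT G)$ the Kummer class of the identity map of $\cG$. The $p$-part of $u-s$ defines an extension of local systems on the $k$-variety $\cG$:
$$0\to\VV_pG\to\EE_s\to\Q_p\to0.$$
It splits at $g\in\cG_x(\kappa)$ if and only if $g-z(x)$ is torsion. It is de Rham at $z(x)$, hence everywhere. Let $\cP_s\to\cG$ be the scheme of vectors in $\Fil^0D(\EE_s)$ that map to $1$, a torsor under $\Fil^0\cH$. Applying $\nabla$ to the tautological vector gives a $\nabla$-closed form
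$$\theta_s\in H^0(\cP_s,\Omega^1_{\cP_s/k}\otimes\cH).$$

The pullback of $\EE_s$ by the addition $\cG\times_U\cG\to\cG$ is isomorphic to the Baer sum of $p_1^*\EE_0$ and $p_2^*\EE_s$. Such isomorphisms are unique, since $\VV_pG$ has no invariants at closed points. Therefore $\cP_0$ is a commutative $U$-group scheme, an extension of $\cG$ by $\Fil^0\cH$, and $\cP_s$ is a $\cP_0$-torsor. For points $a$ of $\cP_0$ and $b$ of $\cP_s$ we have
\begin{equation}\label{add}
(a+b)^*\theta_s=a^*\theta_0+b^*\theta_s.
\end{equation}
In particular $\theta_0$ is translation invariant on the fibres over $U$, where it is given by a linear map $\lambda:\Lie\cP_0\to\cH$. For a section $f$ of $\Fil^0\cH\subset\cP_0$ we have $f^*\theta_0=\nabla f$, so $\lambda$ is the inclusion on $\Fil^0\cH$. All this is functorial in $G$.

\begin{lem}\label{lambda} The map $\lambda$ is an isomorphism.
\end{lem}

\begin{proof} The ranks agree, so it suffices to check injectivity at each closed point $x$. A nonzero $\xi\in\ker\lambda_x$ has nonzero image $\ov\xi$ in $\Lie\cG_x$. Along the arc $c\mapsto\exp(c\xi)$ the tautological vector is horizontal and lies in $\Fil^0$, and at $c=0$ it is Galois invariant. By (B), $\EE_0$ splits at $\exp(c\ov\xi)$ for all small $c\in\kappa(x)$. This gives infinitely many torsion points in $\cG_x(\kappa(x))$, which is impossible.
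\end{proof}

So the kernel of $\theta_s$ is a line field on $\cP_s$ transversal to the fibres over $U$.

\begin{prop}\label{germ} For $x\in U(\kappa)$ there is a germ $\tilde z_x$ of analytic section of $\cP_s$ at $x$ such that $\tilde z_x^*\theta_s=0$, the vector $\tilde z_x(x)$ is Galois invariant, and the projection $z_x$ of $\tilde z_x$ to $\cG$ agrees with $z$ near $x$ in $U(\kappa)$.
\end{prop}

\begin{proof} The splitting of $\EE_s$ at $z(x)$ is a $\kappa$-point of $\cP_s$. Let $\tilde z_x$ be the integral curve of $\ker\theta_s$ through it, which converges by the $p$-adic Cauchy theorem. For $y\in U(\kappa)$ near $x$, (B) shows that $\EE_s$ splits at $z_x(y)$, so $z_x(y)-z(y)$ is torsion.

Let $m$ kill $\cG_y(\kappa)_{\rm tors}$ for all $y$ near $x$. The finite \'etale cover of $\cG$ defined by $u-s$ modulo $m$ has a $\kappa$-point above $z(x)$, hence above $z_x(y)$ for $y$ near $x$. So $z_x(y)-z(y)$ is a torsion element of $m\cG_y(\kappa)$, and thus zero.
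\end{proof}

We call $z_x$ the {\em germ} of $z$ at $x$. Being determined by their values, germs are compatible with sums, homomorphisms and base change. The next proposition says that one germ determines $z$ up to torsion.

\begin{prop}\label{rigid} Suppose that $z_{x_0}=0$ for some $x_0\in U(k)$, and let $\EE$ be the restriction of $\EE_s$ to the zero section. There is a local system $\EE'\subset\EE$ such that, at every closed point $x\in U$, inertia acts on $\EE'_x$ through a finite quotient and $\EE'_x\to\Q_p$ is a split surjection. In particular all $z(x)$ are torsion points.
\end{prop}

We need a remark on weights, which will be used again.

\begin{lem}\label{weights} Let $x\in U(\kappa)$, let $I$ be the inertia group of $\kappa$ and $q$ the order of its residue field. The eigenvalues of Frobenius on $(\VV_p\cG_x)^I$ are algebraic numbers of complex absolute value $q^{1/2}$.
\end{lem}

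\begin{proof} The torus has no invariants, so we may assume that $\cG_x$ is an abelian variety. Over the maximal unramified extension, the torsion in the kernel of reduction of its N\'eron model has finite exponent. So $(\VV_p\cG_x)^I$ embeds in the rational $p$-adic Tate module of the group of geometric points of the special fibre. Only the abelian part of that fibre contributes, and Weil's theorem applies.
\end{proof}

\begin{proof}[Proof of Proposition \ref{rigid}] Here $\tilde z_{x_0}$ is a horizontal germ in $\Fil^0D(\EE)$ whose value at $x_0$ is a Galois invariant vector $e\in\EE_{x_0}$. The orbit of $e$ under $\pi_1(U_{\ov k})$ spans a $\pi_1(U)$-stable subspace, which defines $\EE'$. Let $\cN\subset D(\EE')$ be the smallest subbundle containing $\tilde z_{x_0}$, and $r$ its rank. Then $\cN\subset\Fil^0$. Moreover $\cN$ is stable under $\nabla$, since the annihilator of a horizontal germ is.

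By (C), some power $(\det\cN)^{\otimes m}\subset D({\rm Sym}^m\bigwedge^r\EE')$ is spanned by a horizontal section $w$. By the equality of dimensions in (A), $w$ lies in $D(\LL)$, where $\LL$ is the largest geometrically constant subsystem of ${\rm Sym}^m\bigwedge^r\EE'$. Identify $D(\EE')_{x_0}\otimes B_{\rm dR}$ with $\EE'_{x_0}\otimes B_{\rm dR}$, and let $\pi_1(U_{\ov k})$ act on it $B_{\rm dR}$-linearly. This group fixes $w(x_0)$, so it stabilizes $\cN_{x_0}\otimes B_{\rm dR}$. As that subspace contains $e$, we get $\cN=D(\EE')$.

Thus all Hodge--Tate weights of $\EE'$ are zero, and inertia acts on each stalk through a finite quotient \cite{Sen}. Over a finite Galois extension of $\kappa(x)$ making $\EE'_x$ unramified, Frobenius has no eigenvalue $1$ on $\EE'_x\cap\VV_p\cG_x$, by Lemma \ref{weights}. So $1\in\Q_p$ has a unique invariant lift there, which by uniqueness is invariant over $\kappa(x)$.
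\end{proof}

\section{Locally trivial classes in Tate modules}\label{svan}

\begin{theo}\label{vanish} A class $s\in H^1(U,\TT G)$ that vanishes at every closed point of $U$ is zero.
\end{theo}

The decomposition groups of closed points need not generate $\pi_1(U)$, so Chebotarev's theorem is not available on $U$. We shall use it on the components of a special fibre, together with a variant of an argument of Serre \cite{Se}.

\begin{lem}\label{serre} Let a profinite group $\Gamma$ act continuously by affine maps on a finite-dimensional affine space $\mathbb B$ over $\Q_\ell$, whose vector space has a $\Gamma$-stable filtration. Let $\Phi\subset\Gamma$ be dense. Suppose that each $\phi\in\Phi$ has a fixed point in one given compact subset of $\mathbb B$, and that its eigenvalues on each graded piece are algebraic, with a common complex absolute value different from $1$. Then $\Gamma$ has a fixed point.
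\end{lem}

\begin{proof} Suppose first that there is one graded piece $M$, and replace $\Gamma$ by its image, an $\ell$-adic Lie group. By compactness every element has a fixed point. So $\Gamma$ contains no nonzero translation, and $\Lie\Gamma$ embeds in ${\rm End}\,M$. Let $\phi\in\Phi$ fix $e$. The derivative $\Lie\Gamma\to M$ of the orbit map of $e$ is $\phi$-equivariant. The eigenvalues of $\phi$ have absolute value 1 on the source but not on the target, so this derivative is zero. Hence an open normal subgroup fixes $e$. It contains a power of $\phi$, so it fixes no other point, and $\Gamma$ fixes $e$.

In general, let $M$ be the smallest step of the filtration. By induction $\Gamma$ fixes a point of $\mathbb B/M$, which is the only point there fixed by any given $\phi\in\Phi$. The first case then applies to its preimage.
\end{proof}

\begin{proof}[Proof of Theorem \ref{vanish}] Fix $\ell$. The $\ell$-part of $s$ defines a torsor $\mathbb S$ under $\TT_\ell G$ with an action of $\pi_1(U)$; it is a compact subset of an affine space $\mathbb S_\Q$. We must find a fixed point in $\mathbb S$. Each decomposition group of a closed point fixes a point of $\mathbb S$, and its open subgroups fix no other point of $\mathbb S_\Q$. So it suffices to find a point of $\mathbb S_\Q$ fixed by an open normal subgroup of $\pi_1(U)$, and we may pass to finite \'etale covers.

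If $\ell=p$, we apply Proposition \ref{rigid} with $z=0$. It gives a stable affine subspace of $\mathbb S_\Q$ that contains all the fixed points just mentioned, and on which each inertia group of a closed point acts through a finite quotient. We replace $\mathbb S_\Q$ by this subspace and $\mathbb S$ by its intersection with it. For any $\ell$, we may then assume that $\pi_1(U)$ acts through a torsion-free pro-$\ell$ group $Q$, and that $Q$ acts faithfully.

Choose a regular proper model $\cX$ of $X$ over the integers of $k$ in which the complement $\Delta$ of $U$ is a strict normal crossings divisor. Let $\widetilde\cX$ be its normalization in the $Q$-cover, and write $Q_\xi$ for the stabilizer of $\xi\in\widetilde\cX$. If $\ell\ne p$, the cover is tame along $\Delta$. If $\ell=p$, it is unramified along every horizontal curve meeting $U$, hence \'etale over $\cX$ (\cite{KS}, Proposition 4.1).

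Let $\eta$ be a generic point of the special fibre of $\widetilde\cX$, above a component $C$ of $\Delta$. Let $I\subset Q_\eta$ be the inertia group, and $y$ a closed point in the closure of $\eta$. By Abhyankar's lemma:
\begin{itemize}
\item[(a)] $\eta$ is the only point above the generic point of $C$ that specializes to $y$, so $Q_y\subset Q_\eta$.
\item[(b)] If $y$ lies above no other component of $\Delta$, then $Q_y$ is generated by $I$ and a Frobenius element at $y$. It is a decomposition group of the closed point of $U$ given by a regular curve transversal to $C$ at the image of $y$.
\end{itemize}
Also, every $Q_y$ contains a decomposition group of a closed point of $U$, so it has at most one fixed point.

We apply Lemma \ref{serre} to $\Gamma=Q_\eta/I$ and $\mathbb B=\mathbb S_\Q^I$. For $\Phi$ we take the Frobenius elements above a small dense open subset of $C$. They are dense by Chebotarev's theorem, and by (b) they have fixed points in $\mathbb S^I$. For $\ell=p$, the condition on eigenvalues is Lemma \ref{weights}. For $\ell\neq p$, the space $(\VV_\ell G)^I$ is an extension of a subspace of $(\VV_\ell A)^I$ by $(\VV_\ell T)^I$. Here $(\VV_\ell A)^I$ is the Tate module of the special fibre of the N\'eron model, a commutative algebraic group over the function field of $C$. Its toric and abelian parts give a filtration of the required kind, with absolute values $q_y$ and $q_y^{1/2}$, where $q_y$ is the order of the residue field of $C$ below $y$.

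So $Q_\eta$ has a fixed point $e_\eta$, which is unique and lies in $\mathbb S$. By (a), we have $e_\eta=e_{\eta'}$ whenever the closures of $\eta$ and $\eta'$ meet. Let $Q_n$ be the kernel of the action on $\mathbb S$ modulo $\ell^n$. The class of $e_\eta$ modulo $\ell^n$ depends only on the image of $\eta$ in $\widetilde\cX/Q_n$. The special fibre of $\widetilde\cX/Q_n$ is connected, and two of its components that meet lift to components that meet. Hence all $e_\eta$ agree modulo $\ell^n$ for every $n$, and their common value is fixed by $Q$.
\end{proof}

\section{Zariski closures of germs}\label{sgerm}

Let $x\in U(\ov k)$, let $t$ be a local parameter at $x$, and let $\Omega=\bigcup_e\ov k((t^{1/e}))$, with the derivation $\partial=d/dt$. Let $F\cong\ov K$ be the algebraic closure of $K$ in $\Omega$. The germ $z_x$ of a pseudo-section is a point of $G(\Omega)$. Its {\em closure} is the smallest closed subvariety $W$ of $G_F$ with $z_x\in W(\Omega)$; it is irreducible.

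\begin{theo}\label{coset} The closure of $z_x$ is a coset.
\end{theo}

\begin{proof} After a finite extension of $K$, the stabilizer $B$ of $W$ is defined over $K$. The map $G\to G/B$ extends over $U$, by the N\'eron--Ogg--Shafarevich criterion and (\cite{FC}, Proposition I.2.7). So we may assume that $B=0$, and must prove that $z_x\in G(F)$. We write $z,\tilde z$ for $z_x,\tilde z_x$.

Let $h_1,\dots,h_d$ be a horizontal basis of $\cH$ over $\ov k[[t]]$. Its coordinates in an $F$-basis generate a Picard--Vessiot extension $N\subset\Omega$ of $F$. The elements of $N$ that satisfy a linear differential equation over $F$ form a ring $R$ with fraction field $N$. This ring has no nontrivial differential ideal, and is the coordinate ring of a torsor under the differential Galois group (\cite{PS}, Theorem 1.28 and Corollary 1.38). Since $F$ is algebraically closed, the torsor is trivial and the group is connected. By (C) the group has no nontrivial character. Hence $N$ is a rational extension of $F$, and $R^\times=F^\times$ by Rosenlicht's lemma.\smallskip

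\noindent{\em Step 1: $z\in G(N)$.} Lift $\partial$ to the vector field on $\cP_s$ killed by $\theta_s$, and extend it to the base changes of $\cP_s$ to $F$ and $\Omega$. Evaluation at $\tilde z$ commutes with $\partial$. So the ideal of the closure $\widetilde W\subset\cP_{s,F}$ of $\tilde z$ is stable under $\partial$.

Define coordinates $\Phi_i$ on the formal neighbourhood of the section $\tilde z$ by
$$\lambda(\log(y-\tilde z))=\sum_i\Phi_i(y)h_i,$$
where $\log$ is the logarithm of the formal group of $\cP_0$. They are coordinates by Lemma \ref{lambda}. Near the zero section we have $\theta_0=\nabla(\lambda\circ\log)$, because the difference is closed and vanishes on the fibres and on the zero section. From (\ref{add}) and $\tilde z^*\theta_s=0$ we obtain $\theta_s=\sum d\Phi_i\otimes h_i$. Thus $\partial\Phi_i=0$, and $\partial$ acts on $\Omega[[\Phi_1,\dots,\Phi_d]]$ coefficientwise.

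A $\partial$-stable subspace of $\Omega^m$ has a basis with entries in $\ov k$, as one sees from its reduced echelon form. Apply this to the ideal of $\widetilde W$ modulo each power of $(\Phi_1,\dots,\Phi_d)$. Since $\lambda\circ\log$ is defined over $F$ and the $h_i$ over $N$, the formal completion of $\widetilde W_\Omega-\tilde z$ at $0$ is defined over $N$. For any field automorphism $\sigma$ of $\Omega$ over $N$, the irreducible varieties $\widetilde W_\Omega-\tilde z$ and $\widetilde W_\Omega-\sigma\tilde z$ therefore have the same completion at $0$, so they coincide. Projecting to $G$ gives $W_\Omega-z=W_\Omega-\sigma z$, whence $\sigma z=z$. So $z\in G(N)$.\smallskip

\noindent{\em Step 2: $z\in G(F)$.} As $N$ is rational over $F$, we have $A(N)=A(F)$. Choose $\tilde P\in\cP_s(F)$ with the same image in $A$ as $z$. The kernel of $\cP_{0,F}\to A_F$ is the product of $T_F\cong\Gm^r$ and $\Fil^0\cH_F$. Write $\tilde z-\tilde P=(\tau_1,\dots,\tau_r,f)$ accordingly, with $\tau_j\in N^\times$ and $f\in\Fil^0\cH_\Omega$.

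On the $j$-th factor $\Gm$ we have $\theta_0=\lambda_j\,d\tau/\tau+c(\tau)\,dt$, where $c$ is a homomorphism from $\Gm$ to a vector group by (\ref{add}), hence zero. The $\lambda_j\in\cH_F$ are linearly independent by Lemma \ref{lambda}. With $a_j=\partial\tau_j/\tau_j$, formula (\ref{add}) gives
\begin{equation}\label{ode}
\sum_ja_j\lambda_j+\nabla_\partial f\in\cH_F.
\end{equation}
By functoriality the $\lambda_j$ map to zero in $D(\VV_pA)$, whereas $\Fil^0\cH$ injects into it. So the image of $f$ satisfies an inhomogeneous linear system over $F$, and the $F$-span of $1$ and the coordinates of $f$ is stable under $\partial$. By (\ref{ode}) this span contains the $a_j$. Hence $a_j\in R$.

Now $\{b\in R:b\tau_j\in R\}$ is a nonzero differential ideal, so $\tau_j\in R$. The same holds for $\tau_j^{-1}$. Thus $\tau_j\in R^\times=F^\times$, and $z\in G(F)$.
\end{proof}

\section{The Hasse principle for subvarieties}

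\begin{theo}\label{main} Let $Z$ be a closed subvariety of a $G$-torsor $Y$, and let $(P_v)\in Z(\A_K)$ be orthogonal to $H^3(Y,\Q/\Z(2))$.

\noindent $(1)$ There is a closed subvariety $W\subset Z$ such that $W_{\ov K}$ is a finite union of cosets and, for almost all $v$, the reduction of $P_v$ lies in the reduction of $W$.

\noindent $(2)$ If every coset contained in $Z_{\ov K}$ is a coset of a torus, there is a unique $P\in Z(K)$ with $P_v-P\in\bigcap_nnG(K_v)$ for all $v$.
\end{theo}

\begin{proof} Take a model $\cY$ over some $U$ where $(P_v)$ is integral, and let $\cZ$ be the closure of $Z$. By Proposition \ref{descent} and the finiteness of $H^0(U,C_n)$, there is a compatible family $c_n\in H^0(U,C_n)$ whose localizations are the $[P_v]$.

Such a family persists when we extend $K$ finitely and shrink $U$, and we allow these operations in Steps 1--3. This is harmless for (1), as we can take the image of $W$. So assume that $\cY=\cG$. The classes $c_n-[0]$ define $s\in H^1(U,\TT G)$ with $s_v=\delta(P_v)$ for all $v$. This is a pseudo-section, and $z(v)\in\cZ(\kappa(v))$ is the reduction of $P_v$. All germs of $z$ lie in $Z$.\smallskip

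\noindent{\em Step 1: proof of $(1)$.} Choose $x_0$ such that the closure of $z_{x_0}$ has minimal dimension. By Theorem \ref{coset} this closure is the preimage of a point $\ov P$ of some quotient $G/B$, with $B$ connected. We may assume that $x_0$ is rational and that $G/B$ and $\ov P$ are defined over $U$. We can keep $x_0$ in $U$, since $\ov P$ equals the image of $z_{x_0}$ and so is regular at $x_0$.

Let $\ov z$ be the image of $z$ in $G/B$. By Proposition \ref{rigid}, all values of $\ov z-\ov P$ are torsion. As torsion is locally bounded, the germ of $\ov z-\ov P$ at any $x$ is a torsion point $\tau_x\in(G/B)(\ov K)$. The closure of $z_x$ lies in the preimage of $\ov P+\tau_x$, and equals it by minimality. So $\tau_x$ belongs to the set $\Sigma$ of torsion points $\tau$ such that the preimage of $\ov P+\tau$ is contained in $Z_{\ov K}$. By the Manin--Mumford theorem for semi-abelian varieties \cite{Hi}, the Zariski closure $\ov\Sigma$ of this set of torsion points is a finite union of cosets. The preimage $W$ of $\ov P+\ov\Sigma$ lies in $Z$ and contains all germs of $z$. This proves (1).\smallskip

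\noindent{\em Step 2: the abelian part.} Assume now the hypothesis of (2). Then $B$ is a torus and $W$ has finite image in $A$. Denoting images in $A$ by a subscript, we get $m(z_A-\ov P_A)=0$ for some $m>0$. By Theorem \ref{vanish}, the class $s_A-\delta(\ov P_A)$ is killed by $m$. The exact sequence $0\to\TT A\to\TT A\to{}_mA\to0$ shows that it is the Kummer class of a torsion section. So $s_A$ is the class of a section. After extending $K$, we lift this section to $\cG$ and translate by it. We may thus assume that $s$ comes from some $s_T\in H^1(U,\TT T)$. We also arrange that $T=\Gm^r$ and $U(k)\neq\emptyset$.\smallskip

\noindent{\em Step 3: the toric part.} For $v\notin U$ let $a_v\in\widehat\Z^r$ be the residue of $s_T$, that is, the valuation of its localization in $\varprojlim T(K_v)/n$. We claim that $a_v\in\Z^r$.

For some $m>0$, the push-out of $G$ by $m:T\to T$ extends to an extension of the N\'eron model of $A$ over $\cO_v$ by $\Gm^r$. Indeed, extensions of that model by $\Gm$ correspond to sections of the identity component of the N\'eron model of the dual abelian variety (\cite{Mi}, III, Appendix C), and these have finite index. Dividing the $K_v$-points of the push-out by its $\cO_v$-points gives a homomorphism $h:G(K_v)\to\Z^r$ that is $m$ times the valuation on $T(K_v)$. The localization of $s_T$ maps to $P_v$ in $\varprojlim G(K_v)/n$. So $ma_v=h(P_v)\in\Z^r$, which proves the claim.

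Each of the $r$ divisors given by $\sum a_v\,v$ has zero class in $H^2(X,\mu_n)$ for all $n$. It is therefore principal, since $\bigcap_n n\Pic X=0$. After translating by a section of the torus over $U$, the class $s_T$ comes from $H^1(X,\widehat\Z(1))^r$. As $\Pic X$ has finite torsion, this group is $\varprojlim T(k)/n$. Finally take $x\in U(k)$. We have $z(x)\in T(k)$, and $H^1(k,\TT T)\to H^1(k,\TT\cG_x)$ is injective. So the constant class $s_T$ is $\delta(z(x))$, and $z$ is a section.\smallskip

\noindent{\em Step 4: descent.} Return to the original field $K$. We have found a finite extension $L$, which we may take to be Galois, and $P\in Y(L)$ with the same reduction as $P_v$ at almost all places of $L$. This property determines $P$ and is shared by its conjugates, so $P\in Y(K)$. Almost all its reductions lie in $\cZ$, so $P\in Z(K)$.

Over a small $U$, the classes $c_n-[P]$ define an element of $H^1(U,\TT G)$ that vanishes at all closed points. It is zero by Theorem \ref{vanish}, so $\delta(P_v-P)=0$ for all $v$, as required. Conversely, this condition forces $P$ and $P_v$ to have the same reduction for almost all $v$, which gives uniqueness.
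\end{proof}

\begin{rema} Suppose that $G$ is an abelian variety, that $Z_{\ov K}$ contains no coset of positive dimension, and that $Z(K)=\emptyset$. Then some {\em finite} subgroup of $H^3(Y,\Q/\Z(2))$ is orthogonal to no point of $Z(\A_K)$.

Suppose not. All adelic points are integral over a fixed $U$. For each $n$ and $U'\subset U$, Proposition \ref{descent} (1) gives an $n$-covering of $\cY$ to which a point of $\cZ(\kappa(v))$ lifts for each $v\in U\setminus U'$. As there are finitely many $n$-coverings, we obtain a compatible family $(c_n)$ with this property for all $v\in U$. By compactness some $z(v)\in\cZ(\kappa(v))$ lifts to all of them. Steps 1 and 2 and the first paragraph of Step 4 use nothing else, and they produce a point of $Z(K)$.
\end{rema}

\begin{cor}\label{curves} Let $Z$ be a smooth proper geometrically integral $K$-curve of genus $g$ with an adelic point orthogonal to $H^3(Z,\Q/\Z(2))$. If $g\neq1$, then $Z(K)\ne\emptyset$. For $g=1$ this can fail.
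\end{cor}

\begin{proof} Conics satisfy the Hasse principle because $\Sha^2(\Gm)=0$ (\cite{HS}, Remark 3.5). For $g\geq2$ apply Theorem \ref{main} (2) to the embedding of $Z$ in the torsor $\Pic^1_{Z/K}$. The case $g=1$ is Proposition \ref{examples} (1).
\end{proof}

\end{document}
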